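# Automated Calculation with Many Legs and Many Loops in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** I prove that large classes of convergent Euclidean scalar Feynman integrals, including all primitive periods, can be computed to relative accuracy $\varepsilon$ in randomized time polynomial in the size of the diagram and in $1/\varepsilon$. For massive $\phi^3$ theory in up to three dimensions, the sum of all one-particle irreducible diagrams can be computed at any fixed Euclidean momenta in time polynomial in the loop order and in $1/\varepsilon$. For soft momenta, the time is also polynomial in the number of legs. With unrestricted legs and momenta, approximating even one diagram is NP-hard.

## 1 Introduction

Precise predictions for multi-particle processes need many legs and many loops at once. In his summary of ACAT 2002, Ohl [1] observed that automated systems could handle one or the other. He called the remainder a "terra incognita" and asked for semi-numerical methods that scale. Such a method faces three obstacles: 1) the number of diagrams grows factorially, 2) so does the number of Hepp sectors of each diagram, and 3) Monte Carlo weights tend to have exponentially large relative variance.

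The strongest progress at high loop order has come from tropical geometry. Borinsky's quadrature [2] integrates one diagram with exponential time and memory, and [2] raises the question whether polynomial cost is possible. Salvatori [3] and Borinsky [4] sample all diagrams of one order together. In [4] each sample has polynomial cost, which is taken to suggest that perturbation theory itself has polynomial complexity. The number of samples needed, however, is observed to grow exponentially [5]. Moult and Wang [5] added annealing and reached 325 loops in three-dimensional $\phi^3$ theory, with an observed power-law cost. I know of no proved polynomial bound on the cost of reaching a given accuracy by any of these methods.

This paper proves such bounds for different algorithms. For single diagrams, it answers the question of [2] positively for large classes and shows that some restriction is necessary. For the sum of diagrams, it establishes the polynomial complexity suggested in [4] for the $\phi^3$ theory studied in [4,5], in the continuum and in infinite volume.

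## 2 Polynomial-Time Calculation Systems

To *approximate* $A>0$ will mean to perform the task

$$
\{\text{diagram or order, masses, momenta, }\varepsilon\}\ \Longrightarrow\ \hat A,\qquad \Pr\big(|\hat A-A|\le\varepsilon A\big)\ge\tfrac34 .
$$

Taking a median of repeated runs makes the failure probability exponentially small. Masses and momenta are rational inputs, and the dimension $D$ is a fixed positive integer. Real arithmetic, elementary functions and uniform random numbers have unit cost.

Let $G$ be a connected graph with $E$ edges, $L$ loops, masses $m_e\ge0$ and Euclidean external momenta $p_1,\dots,p_n$ that sum to zero. Its integral is

$$
I(G;p)=(4\pi)^{-DL/2}\int_{x>0}d^Ex\;\mathcal U^{-D/2}e^{-M-Q}, \tag{1}
$$

$$
\mathcal U=\sum_T\prod_{e\notin T}x_e,\qquad M=\sum_em_e^2x_e,\qquad Q=\min_k\sum_ex_ek_e^2 .
$$

Here $T$ runs over spanning trees and $k$ over routings that conserve momentum. The polynomial $\mathcal F=\mathcal U\,(M+Q)$ has nonnegative coefficients. With $\omega=E-DL/2$, one has $I=(4\pi)^{-DL/2}\Gamma(\omega)P$, where

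$$
P=\int_{x_E=1}d^{E-1}x\;\mathcal U^{\omega-D/2}\mathcal F^{-\omega}. \tag{2}
$$

For $\omega=0$, $P$ is the period of $G$. Put $m=\min_em_e$.

**Theorem 1.** *Whenever they converge, the following can be approximated in time polynomial in the input length and $1/\varepsilon$:*

*(a) $P$, if $0\le\omega\le D/2$, for arbitrary masses and Euclidean momenta;*

*(b) $I(G;p)$, if $m>0$ and $\sum_i|p_i|\le2m$.*

*For $m>0$ and arbitrary Euclidean momenta, a convergent $I(G;p)$ can be approximated in time polynomial in these quantities and in $\kappa^\omega$, where $\kappa=1+(\sum_i|p_i|/2m)^2$.*

In a renormalizable theory, $\omega$ does not depend on $L$. For example, $\omega=(n-4)/2$ in four-dimensional $\phi^4$ theory. There, (a) covers all primitive periods and all convergent diagrams with six or eight legs, at every loop order.

**Theorem 2.** *For each $D$, approximating convergent integrals (1) within a factor of two is NP-hard if the graph and the Euclidean momenta are unrestricted, even when all masses are 1.*

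Now consider $\phi^3$ theory with unit mass and $D\in\{1,2,3\}$. Let $\Gamma_{n,L}(p)$ be the sum of $I(G;p)/|\mathrm{Aut}\,G|$ over all one-particle irreducible (1PI) diagrams with $n\ge0$ labelled legs and $L\ge3$ loops. The main result is the following.

**Theorem 3.** *There is a constant $C$ such that $\Gamma_{n,L}(p)$ can be approximated, for all Euclidean momenta, in time*

$$
\mathrm{poly}(n,L,1/\varepsilon)\cdot\exp\Big(C\,(1+n/L)\sum_ip_i^2\Big).
$$

The algorithm averages repetitions of three steps.

1. Draw a uniformly random pairing of the half-edges of $V=2L-2$ labelled cubic vertices. There are $B_V=(3V-1)!!$ pairings.
2. Compute the weight $W$ of the resulting vacuum graph $G$ by Theorem 1. Here $W=I(G;0)$ if $G$ is 1PI, and $W=0$ otherwise.
3. Attach the legs at random points of the graph and multiply by $e^{-Q}$.

The difficulty is to exclude that rare graphs dominate the average. Write $\|u\|_H^2=\int(|\nabla u|^2+u^2)$, and let $S$ be the sharp constant in the Sobolev inequality $\int|u|^3\le S\|u\|_H^3$ on $\mathbb R^D$.

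**Theorem 4.** *For every integer $r\ge1$ there is a constant $C$ such that, for all even $V\ge4$,*

$$
V^{-C}S^{rV}\le\mathbb E\,W^r\le V^CS^{rV}.
$$

The relative variance is therefore polynomial. This contrasts with the heavy tails observed for massless $\phi^4$ periods [6], which led [4] to expect uniform sampling of graphs to be inefficient.

For $r=1$, Theorem 4 gives $\Gamma_{0,L}=L!\,(3S^2/2)^LL^{O(1)}$, where $2/(3S^2)$ is the instanton action. Rigorous growth rates of this kind are known for $\phi^4$ theories [7], and a heuristic derivation of the instanton from random regular graphs is described in [8]. The algorithm needs the higher moments as well, and it needs polynomial precision.

Several ideas are borrowed. Convexity of Euler integrands in logarithmic coordinates is classical (see [9]), and comparison with the largest monomial underlies [2]. Multiplicativity of operator norms was used in [10] to bound second moments of finite spin systems on random regular graphs. Step 3 is the worldline representation [11].

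## 3 Analysis of the Components

Below, $c$ and $C$ are positive constants that may change from line to line. They depend only on $D$ and $r$.

### 3.1 Single Diagrams

I use the following result [12,13]. Let $\Psi:\mathbb R^d\to\mathbb R$ be convex, with $e^{-\Psi}$ integrable. Suppose a ball of radius $t$ about a known point lies in every sublevel set of probability at least $1/8$, and the mean squared distance from that point is at most a known $R^2$. Then $\mathrm{poly}(d,\log(R/t),1/\varepsilon)$ operations and evaluations of $\Psi$ suffice to approximate $\int e^{-\Psi}$. They also suffice to sample its density within total variation distance $\varepsilon$.

**Lemma 5.** *Let $\Psi$ be convex, with $\Psi(y)\ge2^{-N}|y|-2^N$ everywhere and $\Psi\le2^N$ on the unit ball. Then both tasks take $\mathrm{poly}(d,N,1/\varepsilon)$ operations and evaluations.*

*Proof.* The minimum is attained within radius $2^{2N+1}$. The ellipsoid method [14] finds $y_1$ with $\Psi(y_1)\le\min\Psi+\varepsilon$. Put $t=\varepsilon2^{-N-1}$. By convexity, $\Psi\le\Psi(y_1)+\varepsilon$ on the ball of radius $t$ about $(1-t)y_1$.

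Replace $\Psi$ by $\max(\Psi,\Psi(y_1)+\varepsilon)$. This changes the integrand by a factor of at most $e^{2\varepsilon}$ and puts the ball inside every nonempty sublevel set. The assumed bounds allow $R=2^{O(N)}\mathrm{poly}(d)$. ∎

*Proof of Theorem 1.* Put $x_e=e^{y_e}$. Both $\mathcal U$ and $Q$ are computed in polynomial time from the weighted graph Laplacian, by a determinant and a linear system. In both cases below, the upper bound of Lemma 5 is immediate, with $N$ polynomial in the input length. It remains to check convexity and the lower bound.

(a) The integrand of (2) becomes $e^{-\Psi}$, where $y_E=0$ and

$$
\Psi=(D/2-\omega)\log\mathcal U+\omega\log\mathcal F-\sum_ey_e .
$$

The logarithm of a positive sum of exponentials of linear forms is convex, and both prefactors are nonnegative. So $\Psi$ is convex.

Define $\Psi^{\rm tr}$ by replacing each polynomial by the maximum of its monomials, without their coefficients. Then $|\Psi-\Psi^{\rm tr}|$ is bounded by a polynomial in the input length. If $\Psi^{\rm tr}(y)\le0$ for some $y\ne0$, the integrand would be bounded below on a tube around the ray through $y$, contradicting convergence.

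Hence $2\Psi^{\rm tr}$ is the support function of a polytope with the origin in its interior. Its vertices have integer coordinates of size $O(D)$. By Cramer's rule, every facet has distance at least $2^{-\mathrm{poly}(E)}$ from the origin. This gives the lower bound.

(b) Now $\Psi=\frac D2\log\mathcal U-\sum_ey_e+M+Q$. Along any direction in momentum space, the minimizing routing is an electrical current. Such a current has no directed cycles, so on each edge it is at most the total inflow. Therefore

$$
|k_e|\le\tfrac12\sum_i|p_i| . \tag{3}
$$

Let $p_v$ be the external momentum entering vertex $v$. The dual formula for $Q$ is

$$
Q=\max_\varphi\Big[2\sum_vp_v\cdot\varphi_v-\sum_{e=vw}(\varphi_v-\varphi_w)^2/x_e\Big].
$$

Freeze $\varphi$ at the maximizer for $y$. This gives $Q(y+th)\ge2Q(y)-\sum_ex_ek_e^2e^{-th_e}$, with equality at $t=0$. Consequently

$$
\frac{d^2}{dt^2}(M+Q)(y+th)\Big|_{t=0}\ \ge\ \sum_eh_e^2x_e(m_e^2-k_e^2)\ \ge\ 0,
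$$

and $\Psi$ is convex.

Up to an additive constant of polynomial size, $\Psi$ is at least

$$
\tfrac D2\max_T\sum_{e\notin T}y_e-\sum_ey_e+2\sum_e\max(y_e,0).
$$

By convergence, this function is positive at nonzero $y\le0$. Raising a coordinate above zero increases it strictly, so it is positive at all $y\ne0$. The polytope argument applies again.

For the last statement, integrating out the overall scale shows that $I(G;p)/I(G;0)$ is the mean of $(1+Q/M)^{-\omega}$ in the zero-momentum density. By (3), this variable lies in $[\kappa^{-\omega},1]$. Hence $O(\kappa^\omega/\varepsilon^2)$ samples from case (b) suffice. ∎

### 3.2 Hard Momenta

*Proof of Theorem 2.* It is NP-hard to find the least number $t$ of edges that connect $n\ge2$ given terminals in a connected graph [15]. Subdivide each edge into $D$ edges of unit mass. Inject parallel momenta of size $\Lambda\ge1$ at $n-1$ terminals, and remove their sum at the last one.

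For an edge set $\gamma$ with $L(\gamma)$ loops, put $\omega(\gamma)=|\gamma|-DL(\gamma)/2$. The subdivision ensures $\omega(\gamma)\ge|\gamma|/2$, so (1) converges. If $\gamma$ connects the terminals and contains $j$ complete original edges, then $\omega(\gamma)\ge D(j-L(\gamma))\ge Dt$.

Restrict the integral to $x_e\le\Lambda^{-2}$ on an optimal tree and $x_e\le1$ elsewhere. Routing the momenta along that tree gives $I\ge2^{-\mathrm{poly}(E)}\Lambda^{-2Dt}$.

Conversely, let $x_*$ be the least threshold for which the edges with $x_e\le x_*$ connect the terminals. Some cut carries momentum at least $\Lambda$ and has $x_e\ge x_*$ on all its edges. Thus $Q\ge\Lambda^2x_*/E$.

Use $e^{-Q}\le(a/Q)^a$ with $a=Dt-\frac12$. In the sector $x_1\le\dots\le x_E$, bound $\mathcal U$ below by its largest monomial and $M$ by $x_E$. Let $\gamma_j$ be the first $j$ edges. In logarithmic measure, the ratio $x_j/x_{j+1}$ has exponent $\omega(\gamma_j)$, reduced by $a$ if $\gamma_j$ connects the terminals. The scale $x_E$ has exponent $\omega-a$. All these exponents are at least $\frac12$. Summing the $E!$ sectors gives $I\le2^{\mathrm{poly}(E)}\Lambda^{-2Dt+1}$.

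For $\log_2\Lambda$ a sufficiently large polynomial in $E$, an approximation of $I$ therefore determines $t$. ∎

### 3.3 Auxiliary Cutoffs

From now on $D\le3$ and all masses are 1. The proof of Theorem 4 uses two cutoffs, which do not enter the algorithm.

On the torus of side $\ell\ge1$, let $K_{\ell,\delta}=\int_\delta^\infty e^{-x(1-\Delta)}dx$. Its kernel is positive and its Fourier coefficients lie in $(0,1]$. With this propagator, a connected vacuum graph has the value $\ell^DI_{\ell,\delta}(G)$, where

$$
I_{\ell,\delta}=\int_{x>\delta}d^Ex\;e^{-\sum x_e}J_\ell(x),\qquad J_\ell=\ell^{-DL}\sum_ke^{-\sum x_ek_e^2}.
$$

The sum is over conserved lattice momenta. Let $\mathcal A(x)$ be the matrix of $\sum x_ek_e^2$ in an integral cycle basis, so that $\det\mathcal A=\mathcal U$. Poisson summation gives

$$
J_\ell=(4\pi)^{-DL/2}\,\mathcal U^{-D/2}\Big(\sum_{w\in\mathbb Z^L}e^{-\ell^2w^T\mathcal A^{-1}w/4}\Big)^D .
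$$

The two formulas show that:

- $J_\ell$ decreases in each $x_e$;
- $\mathcal U^{D/2}J_\ell$ increases in each $x_e$;
- $J_\ell$ decreases in $\ell$, so that $I(G;0)\le I_{\ell,0}(G)$.

Let $\langle\cdot\rangle$ be the mean in the normalized integrand at $\delta=0$. By the first property, each $x_e$ is stochastically dominated by a unit exponential variable. Thus, also in infinite volume,

$$
\langle x_e^a\rangle\le\Gamma(1+a)\qquad(a>0). \tag{4}
$$

**Lemma 6.** *Let $G$ be a connected cubic graph without self-loops on $V\ge4$ vertices. Then $I_{\ell,0}(G)$ is finite, and $I_{\ell,0}(G)\le2I_{\ell,\delta}(G)$ for $\delta=(24V)^{-56}$.*

*Proof.* A connected subgraph on $v$ vertices has at most $2v-2$ edges. For $v\ge3$ this follows from the degree bound, and for $v\le2$ from the absence of self-loops and triple edges. Thus every edge set satisfies

$$
L(\gamma)\le|\gamma|/2,\qquad \mathrm{rk}\,\gamma\ge|\gamma|/2,\qquad\omega(\gamma)\ge|\gamma|/4, \tag{5}
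$$

where $\mathrm{rk}\,\gamma=|\gamma|-L(\gamma)$. By power counting, $I_{\ell,0}$ and $\langle x_e^{-s}\rangle$ are finite for $0<s<1/4$.

Fix $x$ and draw a spanning tree $T$ with probability proportional to $\prod_{e\in T}x_e^{-1}$. Put

$$
\gamma_t=\{e:x_e\le t\},\qquad\lambda(t)=\mathrm{rk}\,\gamma_t-\mathbb E|T\cap\gamma_t| .
$$

I claim that

$$
\int_0^\tau\lambda(t)\,\frac{dt}t\le4|\gamma_\tau| . \tag{6}
$$

Let $\gamma^+$ consist of all edges that touch a vertex of $\gamma_\tau$, so $|\gamma^+|\le5|\gamma_\tau|$. Condition on $T\setminus\gamma^+$. Then $T\cap\gamma^+$ is a random spanning tree of a minor $G'$, in which subsets of $\gamma_\tau$ keep their rank. Its law is a Gibbs measure with energy $\sum\log x_e$. The mean energy exceeds the minimum by at most the entropy, which is at most $|\gamma^+|\log2\le4|\gamma_\tau|$.

By the greedy construction of a minimum spanning tree, the excess energy equals

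$$
\int_0^\infty\Big(\mathrm{rk}_{G'}(\gamma_t\cap\gamma^+)-|T\cap\gamma_t\cap\gamma^+|\Big)\frac{dt}t .
$$

The integrand is nonnegative. Keeping only $t\le\tau$ and averaging proves (6).

Insert $t^{-s}=\int_t^\infty s\tau^{-s}\,d\tau/\tau$ and use (6) to obtain

$$
\int_0^\infty st^{-s}\lambda(t)\,\frac{dt}t\le4s\sum_ex_e^{-s}.
$$

Let $q_e=\Pr(e\notin T)=x_e\partial_e\log\mathcal U$. By (5), $\sum_{e\in\gamma_t}q_e\le|\gamma_t|/2+\lambda(t)$. Integrating against $st^{-s}dt/t$ gives

$$
\sum_ex_e^{-s}q_e\le(\tfrac12+4s)\sum_ex_e^{-s}. \tag{7}
$$

Next integrate $\partial_e\big(x_e^{1-s}e^{-\sum x}J_\ell\big)$ over all $x$. The boundary terms vanish because $e$ is not a self-loop. The second monotonicity property gives $x_e\partial_e\log J_\ell\ge-Dq_e/2$. With (4),

$$
\big\langle x_e^{-s}\,(1-s-\tfrac32q_e)\big\rangle\le\langle x_e^{1-s}\rangle\le1 .
$$

Summing over $e$ and using (7) yields $(\frac14-7s)\sum_e\langle x_e^{-s}\rangle\le E$. For $s=1/56$, the probability that some $x_e\le\delta$ is at most $8E\delta^s=\frac12$. ∎

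**Lemma 7.** *The sharp Sobolev constant $S_\ell$ of the torus satisfies $S_\ell\le S(1+Ce^{-c_0\ell})$ for $\ell\ge\ell_0$, with constants $c_0>0$ and $\ell_0\ge1$.*

*Proof.* By compactness there is a maximizer $u\ge0$ with $\|u\|_H=1$. It satisfies $\int u^3=S_\ell$ and $(1-\Delta)u=u^2/S_\ell$. In each coordinate direction, choose a slab of width $\ell/8$ on which $\int u^3\le S_\ell/8$.

Let $\chi_j$ equal 1 within distance $j$ of the midplane and fall linearly to 0 at distance $j+1\le\ell/16$. Let $\mu_j$ be the integral of $u^2$ within distance $j$. Test the equation with $\chi_j^2u$ and apply the Hölder and Sobolev inequalities:

$$
\|\chi_ju\|_H^2=\int|\nabla\chi_j|^2u^2+S_\ell^{-1}\!\int\chi_j^2u^3\le\mu_{j+1}-\mu_j+\tfrac12\|\chi_ju\|_H^2 .
$$

Hence $\mu_j\le\|\chi_ju\|_H^2\le2(\mu_{j+1}-\mu_j)$, so $\mu_j\le\frac23\mu_{j+1}$. It follows that $\|\chi_1u\|_H\le Ce^{-c_0\ell}$.

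Multiply $u$ by $1-\chi_1$ for each direction. The result $\tilde u$ extends by zero from a fundamental cube to $\mathbb R^D$, and $\rho=\|u-\tilde u\|_H\le Ce^{-c_0\ell}$. Therefore $S_\ell^{1/3}=\|u\|_3\le S^{1/3}(1+\rho)+S_\ell^{1/3}\rho$. ∎

### 3.4 Loops: The Upper Bound

Fix $r$, $\ell\ge\ell_0$ and $0<\delta<1$. Put $\Omega=[\ell^D(1+\log\delta^{-1})]^r$.

**Replicas.** On the product of $r$ tori, let $\Phi$ be the smooth Gaussian field with covariance $\mathbf K=K_{\ell,\delta}^{\otimes r}$. Define

$$
A=\int{:}\Phi^3{:}\,,\qquad\psi=3\,\mathbf K\,{:}\Phi^2{:}\,,\qquad|\psi|^2=(\psi,\mathbf K^{-1}\psi).
$$

By Wick's theorem, $Z_V=\mathbb EA^V$ is a sum over all pairings without self-loops. Each has weight $\prod(\ell^DI_{\ell,\delta})^r$, with one factor per connected component. Normalize $z_V=Z_V/(B_VS^{rV})$ and $z_0=1$. All indices of $z$ are even.

The operator $K_{\ell,\delta}^{1/2}:L^2\to L^3$ has norm at most $S_\ell^{1/3}$. These norms are submultiplicative under tensor products. Indeed, apply the bound in one variable, exchange the $L^3$ and $L^2$ norms by Minkowski's integral inequality, and apply it in the other variable. Hence

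$$
\Big(\int\psi^3\Big)^2\le S_\ell^{2r}\,|\psi|^6 . \tag{8}
$$

**Lemma 8.** *For $18\le V\le e^{c_0\ell}$,*

$$
z_{V+2}\le\Big(1+\frac CV+\frac{C\Omega}{V^2}\Big)\max(z_V,z_{V-2}).
$$

*Proof.* Mark two of the $V+2$ vertices, $a$ and $b$. Note that $B_{V+2}\ge(3V)^3B_V$. The following cases cover all pairings in $Z_{V+2}$.

1. *The six half-edges of $a$ and $b$ lead to six distinct other vertices.* Put $(V)_6=V(V-1)\cdots(V-5)$. The total weight is $(V)_6\,\mathbb E[A^{V-6}(\int\psi^3)^2]$. Since $A^{V-6}\ge0$, we may apply (8). Moreover, $(V)_6\,\mathbb E[A^{V-6}|\psi|^6]$ counts the pairings of $Z_V$ together with an ordered triple of vertex-disjoint oriented edges. It is at most $(3V)^3Z_V$. By Lemma 7, this case contributes at most $(1+C/V)z_V$.

2. *The distance between $a$ and $b$ is at most two.* At most nine other vertices are that close to $a$. By symmetry of the labels, the contribution is at most $9z_{V+2}/(V+1)$.

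Otherwise $a$ or $b$ lies on a multiple edge. At the cost of a factor of two, assume that $a$ does.

3. *The edge is triple.* It forms a component of weight $(\ell^D\int K_{\ell,\delta}^3)^r\le C\Omega$, because this integral diverges at most logarithmically. The total weight is at most $CV\Omega Z_V$, which contributes $C\Omega z_V/V^2$.

4. *The edge is double, and the two edges leaving this bubble end at distinct vertices.* By Cauchy–Schwarz, the bubble is at most $(\int K_{\ell,\delta}^2)^r\le C$ at every momentum. All momentum-space propagators lie in $(0,1]$. So the weight is at most $C$ times that of the graph in which one edge replaces the bubble and its two attached edges. That graph has no self-loop and arises in $O(V^2)$ ways. The contribution is at most $Cz_V/V$.

5. *The edge is double, and the two leaving edges end at the same vertex.* These three vertices form a convergent two-loop tadpole of value at most $C$, attached by a bridge. The total weight is at most $CV^3\,\mathbb E[A^{V-2}\int\psi]$. We have $|\int\psi|\le\Omega^{1/2}|\psi|$, and counting oriented edges gives $\mathbb E[A^{V-2}|\psi|^2]=3Z_V/(V-1)$. By Cauchy–Schwarz, the weight is at most $CV^{5/2}(\Omega Z_{V-2}Z_V)^{1/2}$. This contributes $C(\Omega z_{V-2}z_V)^{1/2}/V^2$.

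Add the contributions and move the second to the left-hand side. ∎

A graph in $Z_j$ has at most $j/2$ components, and for $j\le18$ each has weight at most $C\Omega$. Iterating Lemma 8 therefore gives, for $2\le j\le e^{c_0\ell}$,

$$
z_j\le(C\Omega)^{j/2}\qquad\text{and}\qquad z_j\le j^Ce^{C\Omega}. \tag{9}
$$

**First pass.** Choose $\ell_V=\max(\ell_0,c_0^{-1}\log V)$ and $\delta_V=(24V)^{-56}$. Then $\Omega\le C(\log V)^{4r}$. For $V\ge4$ define

$$
a_V=\frac1{B_VS^{rV}}\sum_GI_{\ell_V,0}(G)^r,
$$

summed over connected pairings without self-loops. With $z_V$ taken at these cutoffs, Lemma 6 and (9) give

$$
S^{-rV}\,\mathbb EW^r\le a_V\le2^rz_V\le\exp\big(C(\log V)^{4r}\big). \tag{10}
$$

**Second pass.** The factor $e^{C\Omega}$ in (9) is lost at low orders, where disconnected graphs are important. We remove it by restarting the recursion at a higher order.

Let $V$ be large and keep the cutoffs $\ell_V,\delta_V$. Let $v$ be either of the first two even integers above $\Omega^4$, so $v\le V$. Splitting $v$ vertices into groups of $i$ and $v-i$ with no edges between them carries the factor

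$$
\pi_i=\binom vi\frac{B_iB_{v-i}}{B_v}=\binom vi\binom{3v/2}{3i/2}\Big/\binom{3v}{3i}\le\binom{v/2}{i/2}^{-1}\le\Big(\frac iv\Big)^{i/2}.
$$

The first inequality follows from Vandermonde's identity.

Every graph has either a component with more than $3v/4$ vertices, or a union of components whose size lies in $[v/4,3v/4]$. Also, $I_{\ell_V,\delta_V}\le I_{\ell_j,0}$ for $j\le V$. Hence

$$
z_v\le\Omega\sum_{i<v/4}\pi_iz_i\,a_{v-i}+\sum_{v/4\le i\le3v/4}\pi_iz_iz_{v-i}.
$$

In the second sum, $\pi_i=\pi_{v-i}\le2^{-v/8}$. By (9) and $v\ge\Omega^4$, this sum is at most 1.

In the first sum, the first bound of (9) gives $\pi_iz_i\le(C\Omega/\sqrt v)^{i/2}\le2^{-i}$ for $i\le\sqrt v$. For larger $i$, the second bound gives $\pi_iz_i\le2^{-i}i^Ce^{C\Omega}$, where $i>\Omega^2$. Thus $\sum_{i<v/4}\pi_iz_i\le3$.

Now apply (10) at the much smaller orders $v-i$:

$$
z_v\le3\Omega\exp\big(C(\log v)^{4r}\big)+1\le V .
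$$

The last step holds for large $V$ because $\log v=O(\log\log V)$.

Restart Lemma 8 from the two values of $v$. Since $\sum_{j\ge v}\Omega/j^2\le1$, we obtain $z_V\le V^C$. By (10), this proves the upper bound of Theorem 4. The finitely many small $V$ are absorbed in $C$. ∎

### 3.5 Loops: The Lower Bound

Work on $\mathbb R^D$, with $K=(1-\Delta)^{-1}$. The Sobolev constant is attained [16] by some $u\ge0$ with $\|u\|_H=1$ and $Ku^2=Su$. Put $f=K^{-1/2}u=K^{1/2}u^2/S$. Then $\|f\|_2=1$ and $|\hat f|\le\|u\|_2^2/S\le1/S$.

For a perfect matching $\mu$ of $\{1,\dots,V\}$, let $G_\mu$ be the cycle $1,\dots,V$ with the chords $\mu$. This graph is 1PI. Insert $S^2|\hat f(q)|^2\le1$ into its momentum integral, where $q$ flows through the cycle edge $(V,1)$. In position space, the result is

$$
I(G_\mu;0)\ge S^2\int\prod_idy_i\;u(y_1)u(y_V)\prod_{i<V}K(y_i-y_{i+1})\prod_{ij\in\mu}K(y_i-y_j).
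$$

Decrease the kernel of each chord to $gK_{\infty,\delta}\,g$, where $g$ is the indicator of a ball. Let $\phi$ be the Gaussian field with covariance $K_{\infty,\delta}$. Then $O=K^{1/2}g\phi K^{1/2}$ is a bounded self-adjoint operator. By Wick's theorem and Jensen's inequality for even $V$, the sum of the decreased integrals over $\mu$ is

$$
\mathbb E\,(f,O^Vf)\ \ge\ \mathbb E\,(f,Of)^V=(V-1)!!\,(gu^2,K_{\infty,\delta}\,gu^2)^{V/2}.
$$

As the cutoffs are removed, the last inner product tends to $(u^2,Ku^2)=S^2$. So the average of $I(G_\mu;0)$ over $\mu$ is at least $S^{V+2}$.

Let $h$ be the number of Hamilton cycles of a random cubic pairing. Weighting pairings by $h$ produces, up to labels, a cycle with a uniformly random matching. Therefore $\mathbb E[Wh]\ge S^{V+2}\,\mathbb Eh$.

In the pairing model, $\mathbb Eh^2/(\mathbb Eh)^2$ is bounded as $V\to\infty$ [17]. Cauchy–Schwarz thus gives $\mathbb EW^2\ge cS^{2V}$. A second application, together with the upper bound for $r=3$, gives

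$$
\mathbb EW\ge\frac{(\mathbb EW^2)^2}{\mathbb EW^3}\ge V^{-C}S^V .
$$

Since $\mathbb EW^r\ge(\mathbb EW)^r$, Theorem 4 follows. ∎

### 3.6 Legs

A 1PI diagram with $n$ legs is a 1PI vacuum graph with $n$ labelled points on its edges. Regard $x_e$ as the length of edge $e$. The Schwinger parameters of the subdivided edges are then equivalent, with unit Jacobian, to the $x_e$ and the positions $\tau_1,\dots,\tau_n$ of the points. The polynomial $\mathcal U$ depends only on $x$, and

$$
Q=-\sum_{i<j}p_i\cdot p_j\,R(\tau_i,\tau_j)\ge0,
$$

where $R$ is the effective resistance.

In the vacuum density, $X=\sum_ex_e$ is Gamma distributed with parameter $\omega=3L-3-DL/2$, independently of the shape $\xi=x/X$. Integration over the points supplies a factor $X^n$. Therefore

$$
\Gamma_{n,L}(p)=\frac{B_V}{V!\,6^V}\,\frac{\Gamma(\omega+n)}{\Gamma(\omega)}\;\mathbb E\,Y,\qquad Y=We^{-Q}. \tag{11}
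$$

Here $G$ is a uniform pairing, and $\xi$ is drawn from its vacuum density if $G$ is 1PI. The total length is Gamma distributed with parameter $\omega+n$, and the $\tau_i$ are independent uniform points.

To bound $\mathbb EY$ below, we show that resistances are typically bounded. Call $G$ an *$\eta$-expander* if every set of $a\le V/2$ vertices has at least $\eta a$ outgoing edges. The next lemma is a version of the counting argument of [18].

**Lemma 9.** *For each sufficiently small fixed $\eta>0$, a random pairing is connected and not an $\eta$-expander with probability $O(V^{-1/(16\eta)})$.*

*Proof.* A violating set has $1\le b<\eta a$ outgoing edges, so $a>1/\eta$. A given set of $2j$ half-edges is paired within itself with probability at most $\binom{3V/2}{j}^{-1}$. For given $a$ and $b$, the expected number of violating sets is thus at most

$$
\binom Va\binom{3a}b\binom{3V/2}{(3a-b)/2}^{-1}\le\binom{3a}b\binom{V/2}{(a-b)/2}^{-1}\le\binom{3a}b\Big(\frac aV\Big)^{a/4}.
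$$

For small $\eta$, $\sum_{b<\eta a}\binom{3a}b\le2^{a/8}$. The total is then at most $\sum_{1/\eta<a\le V/2}(a/V)^{a/8}$. Splitting this sum at $a=\sqrt V$ proves the claim. ∎

*Proof of Theorem 3.* By Theorem 4, Lemma 9 and Cauchy–Schwarz, we can fix $\eta$ so that $\eta$-expanders carry at least half of $\mathbb EW$ for all large $V$. Decreasing $\eta$ covers the remaining $V$.

Fix a 1PI expander. By the discrete Cheeger inequality [19], its Laplacian has spectral gap at least $\eta^2/6$. With unit resistors, the unit current $j$ between any two vertices therefore has $\sum_gj_g^2\le12/\eta^2$.

Let $\bar R(x)$ be the mean resistance between two independent uniform points. For points on edges $e$ and $e'$, use as a trial flow the current $j^{ee'}$ between one endpoint of each. This gives

$$
X^3\bar R(\xi)=X^2\bar R(x)\le\sum_{e,e'}x_ex_{e'}\Big(x_e+x_{e'}+\sum_gx_g(j_g^{ee'})^2\Big).
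$$

By (4) and Hölder's inequality, the right side has mean at most $CE^2$. By (5), $\langle X^3\rangle\ge\omega^3\ge(E/4)^3$. Since $X$ and $\xi$ are independent, $\langle\bar R(\xi)\rangle\le C/L$.

Put $\sigma=\sum_ip_i^2$. Momentum conservation gives $-\sum_{i<j}p_i\cdot p_j=\sigma/2$, and hence

$$
\mathbb E[Q\mid G]=\tfrac12\sigma\,(\omega+n)\,\langle\bar R(\xi)\rangle\le C\sigma(1+n/L).
$$

Jensen's inequality now gives $\mathbb EY\ge\frac12e^{-C\sigma(1+n/L)}\,\mathbb EW$. Since $Y\le W$, Theorem 4 yields

$$
\frac{\mathbb EY^2}{(\mathbb EY)^2}\le V^Ce^{C\sigma(1+n/L)} .
$$

By Chebyshev's inequality, $N=O(\varepsilon^{-2}V^Ce^{C\sigma(1+n/L)})$ independent copies of $Y$ determine (11) to relative error $\varepsilon/3$ with probability at least $0.9$.

For each copy, Section 3.1 computes $W$ to relative error $\varepsilon/3$ with failure probability at most $1/(100N)$. It also samples $\xi$ within total variation distance $1/(100N)$. The test for irreducibility and the evaluation of $Q$ take polynomial time. A union bound completes the proof. ∎

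## 4 Outlook

Neither the factorial number of diagrams nor the factorial number of sectors forces an exponential cost. In massive $\phi^3$ theory with $D\le3$, Theorem 3 gives polynomial time in legs and loops together whenever $(1+n/L)\sum_ip_i^2=O(\log(n+L))$. For $n\le L$ and momenta of the order of the mass, the cost is $e^{O(n)}\,\mathrm{poly}(L,1/\varepsilon)$.

These are complexity bounds. I have not determined the exponents or implemented the algorithms, and I make no claim that they outperform [5] at accessible orders.

Much of the territory described in [1] remains open. Subdivergences, numerators and thresholds destroy the positivity used here, so the results do not cover gauge theories or physical scattering kinematics. A nearer target is the primitive beta function of four-dimensional $\phi^4$ theory. Theorem 1 already evaluates each of its diagrams in polynomial time, and only control of the sum over graphs is missing.
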